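\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Hermitian structures on flat tori and Hopf manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}

\section*{Abstract}
\begin{quote}
{\footnotesize We prove that, in all dimensions, every orthogonal complex structure on a flat torus is a warped product over an Abelian variety, and that conformally flat Hopf manifolds carry only the standard orthogonal complex structures. Up to finite coverings, this classifies the compact Hermitian manifolds whose Levi-Civita connection is flat and, more generally, the compact conformally flat Hermitian manifolds with virtually solvable fundamental group.}
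\end{quote}

\section*{Introduction}

A \emph{Hermitian structure} on a Riemannian manifold is an integrable orthogonal almost complex structure; the notion depends only on the conformal class of the metric. A Hermitian manifold carries three classical connections, those of Chern, Bismut and Levi-Civita. The compact Hermitian manifolds for which the first or the second is flat are described in \cite{Boo} and \cite{WYZ}, respectively. For the third, Bieberbach's theorem reduces the problem to finding the Hermitian structures on flat tori.

On flat tori of dimension four, all Hermitian structures are constant (see \cite{Woo}, \cite{SalVia}). In \cite{BSV}, it is shown that this fails from dimension six onwards: one may let a constant structure on a subtorus vary holomorphically over a complementary complex torus. The complex manifolds underlying these \emph{warped products} go back to \cite{Bla} and \cite{Som}. In \cite{KYZ}, it is proved that there are no other Hermitian structures on flat tori of dimension six. The problem in higher dimensions, where the construction can also be iterated, is left open there and, to our knowledge, has not been solved since. For the wider class of compact conformally flat Hermitian manifolds, there is a classification in dimension four \cite{Pon}, and the round six-sphere is excluded in \cite{LeB}.

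In \cite{BaiPan}, a horizontally conformal submersion on a three-dimensional conformal manifold is extended to a harmonic morphism on its Heaven space, by the following method. The conformally invariant data are recorded by a complex surface in a twistor space. An Einstein metric provides a holomorphic distribution on that space, and the curves which this distribution cuts on the surface are the fibres of the harmonic morphism. Along these fibres the associated Hermitian structure is parallel \cite{Woo}. For flat metrics, in any even dimension, the fibres of the Gauss map of a Hermitian structure are analogous to these curves. A conformal class may, moreover, contain several flat metrics, each of which cuts the same complex submanifold in a different way.

We consider two questions. Is every Hermitian structure on a flat torus a warped product? What do the two flat metrics of a punctured Euclidean space, exchanged by the inversion, say about Hermitian structures on Hopf manifolds? \emph{We show that every Hermitian structure on a flat torus is a warped product over an Abelian variety, and that every Hermitian structure on a conformally flat Hopf manifold is standard.} In particular, iterating the warped product construction gives nothing new.

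Section 1 sets up the Gauss map of a Hermitian structure and identifies its compact regular fibres on a torus. Section 2 contains the classification for flat tori (Theorem \ref{thm:tori}). In Section 3 we treat Hopf manifolds (Theorem \ref{thm:Hopf}) and deduce the classification of the compact conformally flat Hermitian manifolds with virtually solvable fundamental group (Theorem \ref{thm:main}). We make no claim about other fundamental groups.

\section{The Gauss map of a Hermitian structure}

Manifolds are smooth and connected unless otherwise stated. Throughout, $V$ is a Euclidean space of dimension $2n$, and its inner product $\langle\cdot,\cdot\rangle$ is extended complex bilinearly to $V^{\C}$. On any Grassmannian $\Gr$ of complex subspaces of a complexified Euclidean space, $\omega$ denotes the unitarily invariant K\"ahler form which represents the first Chern class of the tautological quotient bundle.

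Let $Z(V)\subseteq\Gr$ be the projective manifold, with two components, formed by the $n$-dimensional isotropic subspaces of $V^{\C}$. Taking the $(-\mathrm i)$-eigenspace identifies the orthogonal complex structures on the vector space $V$ with the points of $Z(V)$.

\begin{defn}
Let $M$ be an open subset of $V$, or the quotient of $V$ by a lattice, and let $J$ be an orthogonal almost complex structure on $M$. The \emph{Gauss map} of $J$ is the map $W:M\to Z(V)$ given by $W(x)=T^{0,1}_xM$.
\end{defn}

As a smooth complex vector bundle, $(TM,J)$ is isomorphic to $V^{\C}/W$. Hence
\begin{equation}\label{e:c1}
c_1(M,J)=[W^*\omega]\;.
\end{equation}

The following fact is well known; we include its short proof.

\begin{lem}[see \cite{BSV}, \cite{BaiWoo-Herm}]\label{lem:hol}
The structure $J$ is integrable if and only if $W:(M,J)\to Z(V)$ is holomorphic.
\end{lem}

\begin{proof}
For sections $X_1,X_2,X_3$ of $W$, put $\tau(X_1,X_2,X_3)=\langle\partial_{X_1}X_2,X_3\rangle$. As $W$ is isotropic, $\tau$ is a tensor, skew-symmetric in its last two arguments. As $W^{\perp}=W$, the distribution $W$ is involutive if and only if $\tau$ is symmetric in its first two arguments. These two symmetries together force $\tau=0$. Finally, $\tau=0$ says precisely that the derivative of the map $W$ vanishes in the directions of type $(0,1)$.
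\end{proof}

\begin{rem}\label{rem:twistor}
1) The twistor space of $M$ is $M\times Z(V)$, and $J$ is integrable exactly when the graph $S$ of $W$ is a complex submanifold of it. The Levi-Civita connection determines the holomorphic distribution tangent to the slices $M\times\{\mathrm{point}\}$, and this cuts $S$ along the fibres of $W$. These fibres are the counterparts of the curves cut by the contact distribution in \cite{BaiPan}. For $n=2$, the map $W$ is a harmonic morphism \cite{Woo}.

2) The twistor space and $S$ are conformally invariant, whereas the distribution is not. We shall exploit this in Section 3.
\end{rem}

We shall use twice the following observation. Let $N$ be a compact K\"ahler manifold of complex dimension $p\geq1$, with K\"ahler form $\omega_N$, and let $G:N\to\Gr$ be holomorphic. As $G^*\omega$ is semipositive,
\begin{equation}\label{e:deg}
\int_NG^*\omega\wedge\omega_N^{\,p-1}\geq0\,,\quad\text{with equality only if $G$ is constant.}
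\end{equation}

\begin{prop}\label{prop:fibres}
Let $J$ be a Hermitian structure on a flat torus $T$, and let $N$ be a compact complex submanifold of $(T,J)$ along which $J$ is constant. If the normal bundle of $N$ is trivial as a smooth complex vector bundle, then $N$ is a translate of a subtorus.
\end{prop}

\begin{proof}
We may assume $\dim N>0$. Let $J_0$ be the value of $J$ along $N$. Then $N$ is also a complex submanifold of the flat K\"ahler torus $(T,J_0)$, with the same normal bundle. In particular, $N$ is K\"ahler, and the map $G:x\mapsto T_xN$, from $N$ to a Grassmannian of complex subspaces of $(V,J_0)$, is holomorphic. The pull-back by $G$ of the tautological quotient bundle is the normal bundle of $N$. Thus $G^*\omega$ is exact and, by \eqref{e:deg}, $G$ is constant. So $N$ is a compact affine submanifold of $T$.
\end{proof}

\section{Hermitian structures on flat tori}

In this section $T=V/\Gamma$, where $\Gamma$ is any lattice. A subspace $F\subseteq V$ is \emph{rational} if it is spanned by $F\cap\Gamma$. It then determines a subtorus of $T$. The quotient of $T$ by this subtorus is a flat torus $B$, with universal covering $F^{\perp}$; we denote the projection by $\pi:T\to B$.

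\begin{exm}[cf.\ \cite{BSV}, \cite{KYZ}]\label{exm:warped}
Choose

\quad$\bullet$ a rational subspace $F\subseteq V$ of even dimension;

\quad$\bullet$ a constant orthogonal complex structure $J_B$ on $B$, with $(0,1)$-space $W_B\subseteq(F^{\perp})^{\C}$;

\quad$\bullet$ a holomorphic map $W_F:(B,J_B)\to Z(F)$.

\noindent
Let $J$ be the orthogonal almost complex structure on $T$ with Gauss map $W=(W_F\circ\pi)\oplus W_B$. This map is constant in the directions of $F$, and its derivative vanishes in the directions of $W_B$. By Lemma \ref{lem:hol}, $J$ is integrable. We call $J$ a \emph{warped product over $(B,J_B)$}.

The constant structures are obtained for $F=V$. The structure $J$ is nonconstant if and only if $W_F$ is nonconstant, which requires $\dim F\geq4$ and $\dim B\geq2$.
\end{exm}

It costs nothing to describe the holomorphic maps into projective spaces along with the Hermitian structures. For the classification alone, take $\psi$ to be constant in the next statement.

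\begin{thm}\label{thm:tori}
Any Hermitian structure $J$ on a flat torus $T$ is a warped product over an Abelian variety (possibly a point).

More precisely, let $\psi:(T,J)\to\C P^r$ be holomorphic. Then $J$ is given by data $(F,J_B,W_F)$ as in Example \ref{exm:warped}, such that $(B,J_B)$ is an Abelian variety, $\psi$ descends to $B$, and the map $(W_F,\psi):B\to Z(F)\times\C P^r$ is finite.
\end{thm}

\begin{proof}
By Lemma \ref{lem:hol}, the map $f=(W,\psi):(T,J)\to Z(V)\times\C P^r$ is holomorphic. By the theorems of Remmert and Chow, its image $Y$ is an irreducible projective variety. Let $k=\dim_{\C}Y$. If $k=0$ we take $F=V$; so assume $k\geq1$.

\emph{Step 1: the regular fibres of $f$ are parallel.}
Let $C\subseteq T$ be the analytic set where $\dif f$ has complex rank less than $k$. By the theorems of Remmert and Sard, $f(C)$ is a proper subvariety of $Y$. Let $Y^0$ be the complement of $f(C)$ in the smooth locus of $Y$, and let $T^0=f^{-1}(Y^0)$. Then $T^0$ is the complement of a proper analytic subset of $(T,J)$, so it is connected and dense. Also, $f:T^0\to Y^0$ is a submersion.

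Let $N$ be a component of a fibre of this submersion. It is a compact complex submanifold, $J$ is constant along it, and $\dif f$ trivialises its normal bundle. By Proposition \ref{prop:fibres}, $N$ is a translate of a subtorus. Hence $\ker\dif f_x$ is a rational subspace of $V$, for each $x\in T^0$. This subspace depends continuously on $x$, and there are only countably many rational subspaces. As $T^0$ is connected, $\ker\dif f_x$ is a fixed rational subspace $F$.

\emph{Step 2: passing to the quotient.}
On $T^0$ we have $\dif f(F)=0$ and $J(F)=F$. By density, both relations hold on $T$. As $J$ is orthogonal, it also preserves $F^{\perp}$. Therefore $f$ descends to $B$, and
$$W=(W_F\oplus W_B)\circ\pi$$
for some smooth maps $W_F:B\to Z(F)$ and $W_B:B\to Z(F^{\perp})$. Let $J_B$ be the orthogonal almost complex structure on $B$ whose Gauss map is $W_B$.

The differential of $\pi$ maps $W$ onto $W_B$. Since $f$ is holomorphic, the derivatives of $W_F$, $W_B$ and $\psi$, as maps on $B$, vanish in the directions of $W_B$. Thus these maps are holomorphic on $(B,J_B)$, and $J_B$ is integrable by Lemma \ref{lem:hol}. Moreover, $\dim_{\C}B=k$, and $f:B\to Y$ is an immersion on the dense open set $\pi(T^0)$.

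\emph{Step 3: $(B,J_B)$ has a nonzero holomorphic $k$-form.}
The compact complex manifold $(B,J_B)$ maps onto a projective variety of the same dimension, so it is a Moishezon manifold. By Moishezon's theorem (see \cite{Uen}), there is a modification $\mu:\widetilde B\to B$ with $\widetilde B$ a projective manifold. The map $\mu$ has degree one, it is biholomorphic over the complement of an analytic subset of $B$ of codimension at least two, and it induces an isomorphism $H^1(B,\C)\to H^1(\widetilde B,\C)$.

Thus $b_1(\widetilde B)=2k$. By Hodge theory, there are holomorphic one-forms $\alpha_1,\ldots,\alpha_k$ on $\widetilde B$ which, together with their conjugates, give a basis of $H^1(\widetilde B,\C)$. As $B$ is diffeomorphic to a torus, the product of the elements of a basis of $H^1(B,\C)$ is nonzero in $H^{2k}(B,\C)$. Hence $\alpha=\alpha_1\wedge\cdots\wedge\alpha_k$ satisfies $\int_{\widetilde B}\alpha\wedge\overline{\alpha}\neq0$. By Hartogs' theorem, $\alpha$ descends to a nonzero holomorphic $k$-form on $B$.

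\emph{Step 4: $J_B$ is constant.}
Let $E$ be the divisor of this form; it is effective, possibly zero, and $c_1(B,J_B)=-[E]$. Let $\beta$ be the pull-back to $B$, by $f$, of the K\"ahler form of $Z(V)\times\C P^r$. This is a closed semipositive $(1,1)$-form, positive definite on $\pi(T^0)$. Applying \eqref{e:c1} to $B$, we obtain
$$0\leq\int_BW_B^*\omega\wedge\beta^{\,k-1}=-\int_E\beta^{\,k-1}\leq0\;.$$
Therefore the semipositive form $W_B^*\omega$ vanishes wherever $\beta$ is positive definite. So $W_B$ is constant, and $J$ is a warped product over the complex torus $(B,J_B)$.

Finally, the average of $\beta$ over the translations of $B$ is a positive definite $(1,1)$-form cohomologous to $\beta$. Hence $f$ pulls back an ample line bundle to an ample line bundle on $B$. It follows that $B$ is an Abelian variety and that $f$, which can contract no curve of $B$, is finite on $B$.
\end{proof}

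\begin{rem}
1) If $\psi$ is constant, then $F$ is the space of all $v\in V$ with $\partial_vJ=0$. Thus $J$ determines the data of Theorem \ref{thm:tori}. The Hermitian structures on $T$ therefore correspond bijectively to the triples $(F,J_B,W_F)$ for which $(B,J_B)$ is an Abelian variety and $W_F$ is finite.

2) If $n=3$ and $J$ is nonconstant, then $B$ is an elliptic curve and $W_F$ is an elliptic function. We recover the classification of \cite{KYZ}.

3) One may try to use, as the base of a warped product, a flat torus with a nonconstant Hermitian structure. By Theorem \ref{thm:tori}, the warping map then factors through an Abelian variety, and the result is again as in Example \ref{exm:warped}.

4) Step 3 is the familiar Albanese argument for K\"ahler structures on real tori (cf.\ \cite{Cat}), applied to a projective modification.
\end{rem}

\begin{cor}
Any compact Hermitian manifold with flat Levi-Civita connection is finitely covered, holomorphically and isometrically, by a warped product over an Abelian variety. Its universal covering is biholomorphic to $\C^n$.
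\end{cor}

\begin{proof}
The first assertion follows from Bieberbach's theorem and Theorem \ref{thm:tori}.

For the second, lift $J$ to $V=F^{\perp}\oplus F$. The map $(b,y)\mapsto\bigl(b,\,y\bmod W_F(b)\bigr)$ is a diffeomorphism from $V$ onto the total space of the holomorphic vector bundle $F^{\C}/W_F$ over $(F^{\perp},J_B)=\C^k$. The fibrewise linear holomorphic functions on this bundle correspond to the functions $\langle y,\sigma(b)\rangle$, where $\sigma$ is a local holomorphic section of $W_F$. These are annihilated by $W_F$ and by $W_B$, so the diffeomorphism is holomorphic. By Grauert's theorem \cite{Gra}, any holomorphic vector bundle over $\C^k$ is trivial.
\end{proof}

\section{Hermitian structures on Hopf manifolds}

From now on $n\geq2$. A \emph{conformally flat Hopf manifold} is the quotient of $V\setminus\{0\}$ by the group generated by a similarity $\gamma=cA$, where $c>0$, $c\neq1$ and $A\in\mathrm{SO}(V)$. It is diffeomorphic to $S^1\times S^{2n-1}$. Let $\iota(x)=x/|x|^2$ be the inversion of $V\setminus\{0\}$.

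\begin{exm}\label{exm:Hopf}
Let $J_0$ be a constant orthogonal complex structure on $V$ which commutes with $A$. Then both $J_0$ and $\iota_*J_0$ descend to the Hopf manifold. We call the resulting Hermitian structures \emph{standard}. In either case, the quotient is conformally biholomorphic to the quotient of $\C^n\setminus\{0\}$ by a unitary transformation composed with a homothety.
\end{exm}

We shall need the following consequence of \cite{KobOch}. If $X$ is a projective manifold and $c_1(X)=\ell h$, where $\ell$ is an integer and $h$ is the class of an ample line bundle, then
\begin{equation}\label{e:KO}
\ell\leq\dim_{\C}X+1\;.
\end{equation}

\begin{thm}\label{thm:Hopf}
Any Hermitian structure on a conformally flat Hopf manifold is standard.
\end{thm}

\begin{proof}
Lift the structure to a $\gamma$-invariant Hermitian structure $J$ on $V\setminus\{0\}$, with Gauss map $W$. We must show that either $J$ or $\iota_*J$ is constant.

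\emph{Step 1: the two Gauss maps.}
The differential of $\iota$ at $x$ is a positive multiple of the reflection $R_x$ in $x^{\perp}$. By Lemma \ref{lem:hol}, applied to $J$ and to $\iota_*J$, both $W$ and $W'(x)=R_xW(x)$ are holomorphic maps on $(V\setminus\{0\},J)$. They are the Gauss maps of $J$ for the two flat metrics.

Let $P(x)$ be the real plane spanned by $x$ and $Jx$, and let $K=W\cap W'$. As $x\notin W(x)$, we have $K(x)=W(x)\cap x^{\perp}$. This is the $(0,1)$-space of the restriction of $J$ to $P(x)^{\perp}$. Thus $K$ has constant dimension $n-1$, and so it is a holomorphic map into a Grassmannian.

Since $(P^{\perp})^{\C}=K\oplus\overline K$, the plane $P(x)$ is a smooth function of $K(x)$. Hence, if $\dif K_x(v)=0$, then $\dif P_x(v)=0$; differentiating the relation $x\in P(x)$ then gives $v\in P(x)$. Therefore
\begin{equation}\label{e:ker}
\ker\dif K_x\subseteq P(x)\qquad(x\in V\setminus\{0\})\;.
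\end{equation}

\emph{Step 2: a fibration by planes.}
We have $K(\gamma x)=AK(x)$, so the semipositive form $K^*\omega$ descends to the Hopf manifold. There it is exact, since the second Betti number is zero (cf.\ the argument of \cite{LeB}). Hence $(K^*\omega)^n$ has integral zero, and so it vanishes identically. Thus $\ker\dif K_x$ is a nonzero complex subspace for each $x$. By \eqref{e:ker}, it is equal to $P(x)$.

Consequently, $K$ has constant rank, and its fibre through $x$ is a closed surface in $V\setminus\{0\}$. Any point $y$ of this fibre satisfies $y\in P(y)=P(x)$, so the fibre is $P(x)\setminus\{0\}$. Along it $J$ is constant: on $P^{\perp}$ it is determined by $K$, and on $P$ it is one of the two rotations through a right angle.

It follows that $(t,x)\mapsto(\cos t)\,x+(\sin t)\,Jx$ is a free circle action on the unit sphere $S^{2n-1}$. The map $K$ embeds the orbit space $X$ into a Grassmannian, as a compact complex submanifold of dimension $n-1$. Thus $X$ is projective, $K:V\setminus\{0\}\to X$ is a holomorphic submersion, and $W$ descends to a holomorphic map on $X$. We regard $P$ and $P^{\perp}$ as smooth complex vector bundles over $X$, with the complex structures given by $J$.

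The unit circle bundle of $P$ is $S^{2n-1}$. By the Gysin sequence, $H^2(X,\Z)$ is infinite cyclic, generated by $c_1(P)$. Let $h$ be its ample generator. Replacing $J$ by $\iota_*J$ leaves $K$ and $X$ unchanged and replaces $P$ by its conjugate. So we may assume that
$$c_1(P)=-h\;.$$
Define the integer $d$ by $c_1(V^{\C}/W)=d\,h$ on $X$. By \eqref{e:deg}, $d\geq0$, and $d=0$ only if $W$ is constant. As $P\oplus P^{\perp}$ is isomorphic to $V^{\C}/W$,
\begin{equation}\label{e:perp}
c_1(P^{\perp})=(d+1)\,h\;.
\end{equation}

\emph{Step 3: the curvature of $P$.}
For $b\in X$ and $v\in T_bX$, let $a_v\in\Hom_{\R}(P_b,P_b^{\perp})$ be the derivative, in the direction $v$, of the family of planes $P$. If $x\in P_b\setminus\{0\}$, then $a_v(x)$ is the unique vector of $P_b^{\perp}\subseteq T_xV$ which $\dif K$ maps to $v$. As $K$ is holomorphic,
\begin{equation}\label{e:iso}
T_bX\to P_b^{\perp}\,,\quad v\mapsto a_v(x)\,,\quad\text{is a complex linear isomorphism.}
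\end{equation}
Write $a_v=a_v^++a_v^-$, where $a_v^+$ is complex linear and $a_v^-$ is antilinear. Both depend complex linearly on $v$, and
\begin{equation}\label{e:zeta}
a_v(\zeta x)=\zeta\,a_v^+(x)+\overline{\zeta}\,a_v^-(x)\qquad(\zeta\in\C)\;.
\end{equation}

Endow $P$ with the connection given by orthogonal projection from $V$. With respect to a local unit section $e$, its connection form is $\mathrm i\langle Je,\dif e\rangle$. So its curvature is $\mathrm i\theta$, where
$$\theta(v,w)=\langle a_v(Je),a_w(e)\rangle-\langle a_w(Je),a_v(e)\rangle\;,$$
and $[\theta]=-2\pi c_1(P)=2\pi h$. Since $a_{\mathrm iv}=Ja_v$, the form $\theta$ is of type $(1,1)$, and
$$\theta(v,\mathrm iv)=2\,\langle a_v(Je),Ja_v(e)\rangle=2\bigl(|a_v^+(e)|^2-|a_v^-(e)|^2\bigr)\;.$$

By the $\partial\overline{\partial}$-lemma, $\theta=\omega_X+\mathrm i\partial\overline{\partial}u$, for some K\"ahler form $\omega_X$ and some real function $u$ on $X$. Let $b_0$ be a point where $u$ attains its minimum. Then $\theta$ is positive definite at $b_0$; that is, for a unit vector $e\in P_{b_0}$,
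\begin{equation}\label{e:ineq}
|a_v^+(e)|>|a_v^-(e)|\qquad(v\in T_{b_0}X\setminus\{0\})\;.
\end{equation}

\emph{Step 4: the first Chern class of $X$.}
Let $L=\Hom(\det TX,\det P^{\perp})$. Since $c_1(P)$ generates $H^2(X,\Z)$, there is an integer $j$ such that $L$ is smoothly isomorphic to $P^j$. The determinant $D(x)$ of \eqref{e:iso} is a nowhere zero section of the pull-back of $L$ to $S^{2n-1}$. So $D(x)=g(x)\,x^{\otimes j}$, for some function $g:S^{2n-1}\to\C\setminus\{0\}$. As $S^{2n-1}$ is simply connected, $g$ has a logarithm. Hence $j$ is the winding number of the loop $\zeta\mapsto D(\zeta e)\in L_{b_0}\setminus\{0\}$, where $|\zeta|=1$.

By \eqref{e:ineq}, the linear maps
$$v\mapsto\zeta\,a_v^+(e)+s\,\overline{\zeta}\,a_v^-(e)\qquad(|\zeta|=1,\ 0\leq s\leq1)$$
are all invertible. By \eqref{e:zeta}, for $s=1$ their determinants form the loop above. For $s=0$ the determinant is a constant multiple of $\zeta^{n-1}$. Therefore $j=n-1$; that is, $c_1(P^{\perp})-c_1(X)=-(n-1)\,h$. Together with \eqref{e:perp}, this gives
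$$c_1(X)=(n+d)\,h\;.$$
As $\dim_{\C}X=n-1$, the bound \eqref{e:KO} forces $d=0$. Thus $W$ is constant.
\end{proof}

\begin{rem}
For $n=2$, the circles of Step 2 form a conformal foliation of $S^3$ by geodesics. Steps 3 and 4 then amount to the fact, from \cite{BaiWoo-Bern}, that such a foliation is a Hopf fibration. In this dimension, Theorem \ref{thm:Hopf} also follows from \cite{SalVia}.
\end{rem}

To combine the two classifications, we recall a theorem of \cite{Gol} and \cite{Kam} (see also \cite{Mat}). A compact conformally flat manifold of dimension at least three, with virtually solvable fundamental group, has a finite covering which is conformal to a round sphere, a flat torus or a conformally flat Hopf manifold.

\begin{thm}\label{thm:main}
Let $M$ be a compact conformally flat Hermitian manifold, of complex dimension $n\geq2$, whose fundamental group is virtually solvable. Then some finite covering of $M$ is conformally biholomorphic to one of the following:

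{\rm(i)} a flat torus, endowed with a warped product over an Abelian variety;

{\rm(ii)} the quotient of $\C^n\setminus\{0\}$ by the group generated by $cA$, where $c>1$ and $A\in\mathrm U(n)$.
\end{thm}

\begin{proof}
The round sphere $S^{2n}$ has no Hermitian structure: for $n=3$ this is proved in \cite{LeB}, and for the other $n\geq2$ it has no almost complex structure \cite{BorSer}. The two remaining cases are settled by Theorems \ref{thm:tori} and \ref{thm:Hopf}.
\end{proof}

\begin{rem}
1) By the Cheeger--Gromoll splitting theorem, the hypothesis on the fundamental group is satisfied whenever the conformal class of $M$ contains a metric of nonnegative Ricci curvature.

2) For $n=2$ this hypothesis cannot be dropped, as is shown by the product of a round two-sphere and a compact surface of the opposite constant curvature (see \cite{Pon}). We do not know whether it can be dropped for $n\geq3$.
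\end{rem}

\end{document}
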